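\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\w{\wedge}
\def\al{\alpha}
\def\om{\omega}
\def\Om{\Omega}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\vol{\mathrm{vol}}
\def\sH{\mathsf{H}}
\def\sB{\mathsf{B}}

\begin{document}

\title{Completing $G_2$ and $Spin(7)$ metrics from K\"ahler geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K\"ahler reduction produces explicit $G_2$ and $Spin(7)$ metrics on torus bundles over compact hyperK\"ahler four-manifolds, each with one complete and one singular end. We show that the singular end can never be replaced by a compact cap, as Tian and Yau did for the Calabi ansatz. We also prove that, in every dimension, a complete manifold with a parallel spinor, sublinear diameter growth and a nilmanifold end is locally the product of a hyperK\"ahler four-manifold and a flat space. The obstruction can disappear on a finite quotient: we construct a complete manifold with holonomy $G_2$ and volume growth $R^{5/3}$ which is asymptotic to the Apostolov-Salamon metric over a $K3$ surface, divided by an Enriques involution.
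\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the completion problem for the exceptional holonomy metrics obtained by K\"ahler reduction. The simplest of these live on $Y\times\R^+$, where $Y$ is a $\T^2$ or $\T^3$ bundle over a compact hyperK\"ahler four-manifold. We prove three results, none of which assumes any symmetry of the completion.
\begin{enumerate}
\item These metrics are neither ends nor necks of any complete $G_2$ or $Spin(7)$ manifold, even approximately.
\item In any dimension, a complete manifold with a parallel spinor and sublinear diameter growth whose end is diffeomorphic to a nilmanifold times $\R$ has restricted holonomy contained in $SU(2)$. No curvature bound or asymptotic model is assumed. This follows from a count of the parallel spinors on Ricci-flat manifolds with aspherical ends, which is exact up to dimension $8$.
\item For a suitable $K3$ surface, a free $\Z_2$ quotient of the $G_2$ metric \textit{is} the end of a smooth complete manifold with holonomy $G_2$.
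\end{enumerate}
The full statements are Theorem \ref{nocap}, Theorem \ref{count} with Corollary \ref{nil}, and Theorem \ref{main}.\\

\textbf{Motivation.} The Calabi ansatz is an incomplete Ricci-flat K\"ahler metric whose level sets are circle bundles over a Calabi-Yau manifold. Tian and Yau \cite{TY} constructed complete metrics asymptotic to it, and these are the building blocks of the collapsing $K3$ metrics of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}. Over a hyperK\"ahler four-manifold one can use two or three of the K\"ahler forms as curvatures instead of one. This gives the $G_2$ metrics of Apostolov and Salamon \cite{AS} and the $Spin(7)$ metrics of Fowdar \cite{Fow}, first found over $\T^4$ by Gibbons, L\"u, Pope and Stelle \cite{GLPS}. Fowdar asks whether his metrics admit smooth completions, and proposes using them in gluing constructions like that of \cite{HSVZ}. Related collapsing limits of $G_2$ manifolds are discussed by Y.~Li \cite{Li}.

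Ends of this kind are well understood in dimension four. Sun and Zhang \cite{SZ2} classified the ends of hyperK\"ahler gravitational instantons, and M.~Li and Zhang \cite{LZ} have recently treated the general Ricci-flat case. In higher dimensions, Haskins, Hein and Nordstr\"om \cite{HHN} determined the cross-sections of asymptotically cylindrical Calabi-Yau manifolds. Navarro, Pan and Zhu \cite{NPZ} restrict the nilpotent fundamental groups of manifolds with non-negative Ricci curvature and sublinear diameter growth. Their result does not apply here, since a cap may kill the fundamental group of the end. Our first result is a short application of an inequality of Hijazi, Montiel and Zhang \cite{HMZ}. The second combines the regularity theorem of Naber and Zhang \cite{NZ} with arguments modelled on the theory of harmonic functions of polynomial growth \cite{CM,Ding}.

The complete collapsed $G_2$ metrics of Foscolo, Haskins and Nordstr\"om \cite{FHN,FHN2} have volume growth $R^6$. To reach growth $R^{5/3}$ we break both circle symmetries in the interior by inserting families of Atiyah-Hitchin manifolds. This use of the Atiyah-Hitchin manifold comes from physics \cite{Sen,KM}, and was made rigorous in dimension four by Foscolo \cite{Fos}. Our linearised solution is the Green's current used by Sun and Zhang \cite{SZ1}. The final perturbation follows Joyce's $L^2$ method \cite{Joyce}, with one change: we differentiate the equation along the gluing locus, which lets us start from a much cruder approximate solution.\\

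\textbf{Outline of paper.} In section \ref{models} we recall the metrics and show that they have no caps. In section \ref{ends} we count parallel spinors on manifolds with aspherical ends. The remaining sections are independent of section \ref{ends}. Section \ref{perturb} contains the perturbation theorem, section \ref{k3} constructs the $K3$ surface, and section \ref{glue} carries out the gluing.

\section{The generalised Calabi ansatz}\label{models}

\subsection{The basics}
Let $(M,g_M,\om_1,\om_2,\om_3)$ be a compact hyperK\"ahler four-manifold. At each point there is an orthonormal coframe in which
\[\om_1=dx_{01}+dx_{23},\qquad \om_2=dx_{02}+dx_{31},\qquad \om_3=dx_{03}+dx_{12}.\]
We put $\vol=\frac12\om_a^2$, and $J_a\xi=\xi^\sharp\lrcorner\,\om_a$ for a $1$-form $\xi$.

Let $q\le3$, let $H_1,\dots,H_q$ be strictly increasing affine functions of $t$, and let $Y\to M$ be a $\T^q$ bundle with connection forms $e^a$ satisfying $de^a=-H_a'\om_a$. We do not normalise the periods of the $e^a$. Where all $H_a>0$, consider
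\begin{equation}\label{metric}
g_\infty=\Pi^2dt^2+\Pi\, g_M+\sum_{a=1}^qH_a^{-2}(e^a)^2,\qquad \Pi=H_1\cdots H_q.
\end{equation}
For $q=1$ this is the Calabi ansatz. For $q=2$ it is induced by the torsion free $G_2$-structure of \cite{AS}:
\begin{align}
\vp_\infty&=e^{12}\w dt+H_2e^1\w\om_2-H_1e^2\w\om_1-\Pi^2dt\w\om_3,\label{phiinf}\\
*\vp_\infty&=\Pi^2\vol-e^{12}\w\om_3-\Pi\,dt\w(H_2e^1\w\om_1+H_1e^2\w\om_2).\nonumber
\end{align}
For $q=3$ it is the $Spin(7)$ metric of \cite[Cor.~6.1]{Fow}. In both cases the defining form, which we call $\Phi_\infty$, has constant coefficients in the forms
\[\Pi\,dt,\qquad f^a:=e^a/H_a,\qquad \hat\om_a:=\Pi\,\om_a.\]
These forms define an $SU(2)$-structure, which therefore induces the same spin structure as $\Phi_\infty$. The level set $Y_t$ has area proportional to $\Pi$. Its mean curvature, meaning the trace of the second fundamental form, is thus
\[\sH=2\sum_a\mu_a,\qquad \mu_a:=\frac{H_a'}{2H_a\Pi}>0.\]
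As $t\to\infty$ we have $\mu_a/\sH\to1/(2q)$ and $\rho\sH\to q/(q+1)$, where $\rho=\int\Pi\,dt$ is the distance function.

\subsection{An obstruction}
Suppose that a compact spin manifold has non-negative scalar curvature and that its boundary has mean curvature $\sH\ge0$. By \cite{HMZ}, every eigenvalue $\lambda$ of the Dirac operator of the boundary satisfies
\begin{equation}\label{hmz}
|\lambda|\ge\tfrac12\inf\sH.
\end{equation}
The parallel spinor of (\ref{metric}) gives equality on $Y_t$. We now find a smaller eigenvalue.

The spinors fixed by $SU(2)$ form a trivial bundle on $Y_t$. On its constant sections we have $|\nabla\psi|\le C\sH|\psi|$. The Dirac operator acts on them, up to sign, by Clifford multiplication with $\frac14\sum f^a\w df^a$, cf.~\cite{AB}. Since $df^a=-2\mu_a\hat\om_a$ on $Y_t$, this operator is
\[\pm\sum_a\mu_aT_a,\qquad T_a:=\tfrac12f^a\cdot\hat\om_a.\]
The forms $\frac12\hat\om_a$ act on these spinors as anticommuting complex structures, so the $T_a$ are commuting involutions. Multiplication by $f^1$ commutes with $T_1$ and anticommutes with the other $T_a$. If $q\ge2$ there is therefore a joint eigenvector whose signs are not all equal. Its eigenvalue satisfies
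\begin{equation}\label{small}
|\lambda|\le\tfrac12\sH-2\min_a\mu_a .
\end{equation}

\begin{Th}\label{nocap}
Let $q=2$ or $3$, and fix $t_0$ with all $H_a(t_0)>0$. There is $\delta>0$ such that, for $t\ge t_0$, no complete manifold with a torsion free $G_2$- or $Spin(7)$-structure $\Phi$ contains an embedded neighbourhood of $Y_t$ with
\[|\Phi-\Phi_\infty|+\sH^{-1}|\nabla(\Phi-\Phi_\infty)|<\delta\quad\text{along }Y_t.\]
In particular (\ref{metric}) is not a neck of a compact such manifold, and no complete one has an end on which $|\Phi-\Phi_\infty|+\rho|\nabla(\Phi-\Phi_\infty)|\to0$.
\end{Th}
\begin{proof}
For small $\delta$ the two structures induce the same spin structure on $Y_t$. The two mean curvatures differ by $O(\delta\sH)$, and so do the two Dirac operators applied to the unit spinor found above. Since $\mu_a/\sH$ is bounded below for $t\ge t_0$, (\ref{small}) shows that (\ref{hmz}) fails for the metric of $\Phi$.

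It remains to see that $Y_t$ bounds a compact domain on the side of decreasing $t$. If not, then $Y_t$ bounds a non-compact domain on that side, after passing to an infinite cyclic cover when $Y_t$ does not separate. This domain contains a ray that realises the distance to $Y_t$. But $\mathrm{Ric}=0$ and $\sH>0$ force a focal point on the ray.
\end{proof}

\section{Aspherical ends}\label{ends}

Over $\T^4$ the level sets $Y_t$ are nilmanifolds, and the obstruction then has nothing to do with the particular model. In this section $(N^n,g)$ is a complete connected Ricci-flat spin manifold with $n\ge4$. We write $s=2^{[n/2]}$ for the rank of its complex spinor bundle, $\rho=d(p,\cdot)$ and $B_r=B_r(p)$. We assume:
\begin{enumerate}
\item[(A1)] The complement $E$ of some compact set is diffeomorphic to $Y\times\R$, where $Y$ is closed, connected and aspherical.
\item[(A2)] The diameter of $\partial B_r$, measured in $N$, is $o(r)$.
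\end{enumerate}

\subsection{The geometry at infinity}
By (A2) the spaces $(N,r^{-2}g)$ converge to a half-line as $r\to\infty$. Fix a small $\delta>0$ and let $x\in\partial B_r$ with $r$ large. The ball $B_{\delta r}(x)$ contains a neighbourhood of $\partial B_r$, hence a cycle homologous to $Y$ in $E$. It therefore lifts to no proper cover of $E$, so its fundamental group surjects onto $\pi:=\pi_1(Y)$.

We use the following case of \cite[Theorem 1.1]{NZ}. If a Ricci-flat ball $B_2(x)$ is $\delta(n)$-close to an interval, then the image of $\pi_1(B_\delta(x))$ in $\pi_1(B_2(x))$ is virtually nilpotent of rank at most $n-1$. If the rank is $n-1$, then $|\mathrm{Rm}|\le C(n)$ on $B_1(x)$. Hence $\pi$ is virtually nilpotent. Its rank is $n-1$ because $Y$ is closed and aspherical, and we obtain
\begin{equation}\label{decay}
|\mathrm{Rm}|\le C\rho^{-2}.
\end{equation}

The rescaled annuli thus collapse to intervals with bounded curvature. By \cite{Fuk,CFG}, after a small change of their boundaries they fibre with infranil fibre $\Sigma$, and their universal covers do not collapse. As above $\pi_1(\Sigma)\to\pi$ is onto. Both groups are torsion free of the same rank, so this map is an isomorphism. The universal covers of the annuli are therefore subsets of the universal cover $\tilde E$.

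Given $r_i\to\infty$, a subsequence of $(\tilde E,r_i^{-2}g,\pi)$, based over $\partial B_{r_i}$, converges smoothly and equivariantly to a connected Ricci-flat manifold $X$ with a proper isometric action of a Lie group $G$. We call $X$ a \textit{blow-down}. The limit of $\rho/r_i$, still called $\rho$, identifies $X/G$ with $(0,\infty)$. The identity component $G^0$ is nilpotent and acts transitively on the level sets, which are connected hypersurfaces. Its stabilisers are compact, hence central, hence trivial. So
\[X=(0,\infty)\times G^0,\qquad g_X=d\rho^2+g_\rho,\]
with $g_\rho$ left-invariant.

The action of $\pi$ on the spinors of $\tilde E$ converges to the action of a group $\hat G$, which covers $G$ with kernel contained in $\{\pm1\}$. The $\hat G$-invariant spinor fields are the sections of a bundle $I$ over $(0,\infty)$, whose fibre is the subspace fixed by the stabiliser of a point. We write $k$ for the rank of $I$.

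\subsection{The reduced Dirac equation}
Let $\nu=\partial_\rho$, let $\sH$ be the mean curvature of the level sets of $X$, and let $a(\rho)$ be their area density, so that $a'=\sH a$. Put $\sigma=-\rho^2\,\mathrm{scal}(g_\rho)$.

\begin{Lemma}\label{ode}
We have $\sigma\ge0$, $0\le\rho\sH\le1$ and
\begin{equation}\label{sigma}
\int_1^\Lambda\sqrt\sigma\,\frac{d\rho}\rho\le\frac12\log\Lambda+1.
\end{equation}
An invariant spinor $\psi$ is harmonic if and only if $u=\sqrt a\,\psi$ satisfies $u'=\sB u$. Here $\sB$ is self-adjoint, anticommutes with $\nu$ and has $\operatorname{tr}\sB^2=s\sigma/(8\rho^2)$. Moreover $|\sB|\le C/\rho$, with $C$ independent of the blow-down. If $n=8$, the eigenvalues of $\sB$ are at most $\sqrt{7\sigma/8}/\rho$.
\end{Lemma}
\begin{proof}
For fixed $\rho$ choose an orthonormal basis of the nilpotent Lie algebra of $G^0$ whose structure constants $c_{ij}^l$ vanish unless $l>i,j$. Then $\mathrm{scal}(g_\rho)=-\frac12\sum_{i<j<l}(c_{ij}^l)^2$. By the Koszul formula the Dirac operator of $g_\rho$ acts on left-invariant spinors as $\frac14\sum_{i<j<l}c_{ij}^le_ie_je_l$. Hence the Dirac equation on $X$ is $\psi'+\frac12\sH\psi=\sB\psi$, with
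\[\sB=\pm\frac14\sum_{i<j<l}c_{ij}^l\,\nu e_ie_je_l .\]
This gives the trace of $\sB^2$. If $n=8$ then $\sB$ preserves the two half-spinor spaces, which have dimension $8$. On each it has trace zero, and its square has trace $\sigma/\rho^2$. The eigenvalue bound follows.

Let $A$ be the second fundamental form. The Riccati and Gauss equations read $\sH'=-|A|^2$ and $\mathrm{scal}(g_\rho)=\sH^2-|A|^2$. So $\sH'\le-\sH^2$ on all of $(0,\infty)$, which forces $h:=\rho\sH\in[0,1]$. Also
\[\sigma=h-h^2-\rho h'\le\tfrac14-\rho h'.\]
Together with $\sqrt\sigma\le\sigma+\frac14$ this proves (\ref{sigma}). Finally, $A$ solves the matrix Riccati equation on $(\rho/2,2\rho)$ without blowing up. So (\ref{decay}) gives $|A|\le C/\rho$, and $\sigma$ is bounded.
\end{proof}

\subsection{Counting parallel spinors}
If $\psi$ is a harmonic spinor on $N$ then $|\psi|^2$ is subharmonic, by the Lichnerowicz formula. So $M_\psi(r):=\sup_{B_r}|\psi|$ is attained on $\partial B_r$. Suppose that the $\psi_i$ are harmonic and uniformly bounded on $B_{\Lambda r_i}$. Then a subsequence of their lifts converges on $\{\rho<\Lambda\}$ to an invariant harmonic spinor $\psi$ on a blow-down, and $M_{\psi_i}(\rho r_i)\to|\psi|(\rho)$.

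\begin{Lemma}\label{space}
For any blow-down there is a space $V$ of harmonic spinors on $N$ with $k/2\le\dim V<\infty$, such that $M_\psi(4r)\le CM_\psi(r)$ for all $\psi\in V$ and all $r\ge r_0$.
\end{Lemma}
\begin{proof}
By Lemma \ref{ode} there is $L$ such that $|\psi|(2\rho)\le\frac12L|\psi|(\rho)$ for every invariant harmonic spinor on every blow-down. We claim that, for $r$ large and $\psi$ harmonic on $B_{2r}$,
\begin{equation}\label{three}
M_\psi(2r)\le LM_\psi(r)\quad\Longrightarrow\quad M_\psi(r)\le LM_\psi(r/2).
\end{equation}
Indeed, counterexamples with $r_i\to\infty$ and $M_{\psi_i}(r_i)=1$ would have a limit with $|\psi|(1)=1$ and $|\psi|(1/2)\le1/L$.

Now let $r_i$ be the sequence defining the given blow-down. Any $\hat G$-invariant function or spinor $\phi$ is a smooth limit of $\pi$-invariant ones on $\{2\le\rho\le4\}$. To see this, take a compactly supported $\chi\ge0$ on $X$ which is positive somewhere on each of these level sets, transplant $\chi$ and $\chi\phi$ to $\tilde E$, and set
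\[\phi_i=\sum_{\gamma\in\pi}\gamma(\chi\phi)\Big/\sum_{\gamma\in\pi}\gamma\chi .\]
Applied to $\rho$, this gives smooth hypersurfaces $\{\rho_i=3\}$ bounding compact domains $\Om_i\subset N$.

Choose the sign in $P=\frac12(1\pm\sqrt{-1}\,\nu)$ so that $U:=P(I|_{\rho=3})$ has dimension at least $k/2$. Prescribing $P\psi$ is a local elliptic boundary condition for the Dirac operator \cite{HMR}, and the adjoint condition has the opposite sign. A harmonic spinor on $\Om_i$ satisfies
\begin{equation}\label{flux}
\int_{\partial\Om_i}\langle\nu\cdot\psi,\psi\rangle=0.
\end{equation}
Either homogeneous condition therefore makes $\psi$ vanish on $\partial\Om_i$, and hence on $\Om_i$. So for each $\phi\in U$ there is a unique harmonic spinor on $\Om_i$ with $P\psi=P\phi_i$. For large $i$ these form a space $V_i$ of dimension $\dim U$.

Take any $\psi_i\in V_i$ with $\sup|\psi_i|=1$. The corresponding $\phi$ are bounded. By boundary Schauder estimates on $\tilde E$, a subsequence converges up to the boundary to an invariant solution with $|\psi|(3)=1$. This solution vanishes nowhere, so $M_{\psi_i}(2r_i)\le LM_{\psi_i}(r_i)$ for large $i$. It follows that this inequality holds on all of $V_i$ once $i$ is large.

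Iterating (\ref{three}) gives $M_\psi(4r)\le L^3M_\psi(r)$ for $\psi\in V_i$ and $r_0\le r\le r_i/4$. Bases of $V_i$ that are orthonormal in $L^2(B_{2r_0})$ are thus locally bounded. A subsequence converges to a basis of the required space.
\end{proof}

\begin{Th}\label{count}
Let $N^n$ be a complete Ricci-flat spin manifold satisfying (A1) and (A2), and let $\mathcal P$ be its space of parallel spinors. Then $N$ has quadratic curvature decay, and for every blow-down
\[\frac k2-\frac s{16}\le\dim\mathcal P\le\frac k2 .\]
If $n\le8$ then $\dim\mathcal P=k/2$.
\end{Th}
\begin{proof}
In the limit $\mathcal P$ embeds in a fibre of $I$. By (\ref{flux}) its image is isotropic for the non-degenerate Hermitian form $\langle\sqrt{-1}\,\nu\,\cdot\,,\cdot\rangle$. This gives the upper bound.

Let $W\subset V$ be a subspace of dimension $m>0$ with $W\cap\mathcal P=0$. Consider the Hermitian forms
\[Q_r(\psi)=r^{-2}\int_{B_{2r}\setminus B_r}|\psi|^2\]
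on $W$. Since $\nabla^*\nabla\psi=0$, the Caccioppoli inequality gives $\int_{B_r}|\nabla\psi|^2\le4Q_r(\psi)$. The left side increases with $r$ and is eventually positive definite. So $\det Q_r$ is bounded below by a positive constant for large $r$.

Fix $\Lambda>1$ and take any $r_j\to\infty$. Choose bases of $W$ that are orthonormal for the average over $B_{2r_j}\setminus B_{r_j}$. By Lemma \ref{space}, elements of $W$ with $M_\psi(r_j)=1$ subconverge to non-zero invariant solutions. So this average is comparable to $M_\psi(r_j)^2$, and our bases subconverge to $m$ independent solutions of $u'=\sB u$. The normalised volume measures converge to a multiple of $a(\rho)d\rho$, by the first variation formula for the areas of the smoothed level sets. Let $D(\rho)$ be the Gram determinant of the solutions $u$. As $|\sB|\le C/\rho$, along the subsequence
\[\lim_j\frac{\det Q_{\Lambda r_j}}{\det Q_{r_j}}\le C\Lambda^{-m}\frac{D(\Lambda)}{D(1)} .\]

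Now $(\log D)'$ is at most twice the sum of the $m$ largest eigenvalues of $\sB$. The spectrum of $\sB$ is symmetric, so the squares of its positive eigenvalues add up to $s\sigma/(16\rho^2)$. Hence $(\log D)'\le\sqrt{ms\sigma}/(2\rho)$. By (\ref{sigma}),
\[\limsup_{r\to\infty}\frac{\det Q_{\Lambda r}}{\det Q_r}\le C\Lambda^{\sqrt{ms}/4-m},\]
with $C$ independent of $\Lambda$. If $m>s/16$, the right side is less than $1$ for large $\Lambda$. Then $\det Q_{\Lambda^jr}\to0$, which is a contradiction. This proves the lower bound. It also gives $V\subset\mathcal P$ when $n\le7$.

If $n=8$, take $m=1$ and use the last assertion of Lemma \ref{ode}. The exponent becomes $\sqrt{7/8}-1<0$, so again $V\subset\mathcal P$.
\end{proof}

\begin{Cor}\label{nil}
Let $N^n$ be a complete manifold with a non-zero parallel spinor and sublinear diameter growth. Suppose that the complement of a compact set is diffeomorphic to $Y\times\R$, with $Y$ a compact nilmanifold. Then the universal cover of $N$ is the product of $\R^{n-4}$ and a hyperK\"ahler four-manifold, possibly flat.
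\end{Cor}
\begin{proof}
Now $G$ is nilpotent. The stabiliser of a point acts on the Lie algebra of $G^0$ both unipotently and orthogonally, and it fixes $\nu$, so it is trivial. Hence $k=0$ or $k=s$. The upper bound in Theorem \ref{count} excludes $k=0$, so $\dim\mathcal P\ge7s/16$.

The proportion of spinors that are parallel on the universal cover is the product of the proportions for its de Rham factors. By \cite{Wang}, for a non-flat irreducible factor this is $1/2$ if the holonomy is $SU(2)$ and at most $1/4$ otherwise. So there is at most one such factor, and it has dimension four.
\end{proof}

The product of a flat torus with a four-dimensional Tian-Yau space satisfies these hypotheses. The corollary shows in particular that no complete manifold with holonomy $G_2$ or $Spin(7)$ is even bi-Lipschitz at infinity to one of the cohomogeneity one nilmanifold metrics of \cite{GLPS,AS,Fow} over $\T^4$.

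\section{A general existence result}\label{perturb}

Let $\vp$ be a $G_2$-structure on a seven-manifold $N$, not necessarily compact. Let $\mathcal V$ be a locally finite family of compactly supported vector fields spanning every tangent space, and let $v>0$. For a tensor $u$ on $N$, or an $S^1$-invariant tensor on $N\times S^1$, put
\[|u|_l^2=\sum_{j\le l}\ \sum_{V_1,\dots,V_j\in\mathcal V}|\mathcal L_{V_1}\cdots\mathcal L_{V_j}u|^2,\qquad \|u\|^2=v^{-1}\int_N|u|^2_{16}.\]
The fields in $\mathcal V$ may have very different lengths. We suppose that for some constant $A$:
\begin{enumerate}
\item[(V1)] Each point lies in at most $A$ of the supports, and $|\vp|_{16}\le A$.
\item[(V2)] $\sup|f|\le Av^{-1}\int_N|f|_7$ for all functions $f$.
\end{enumerate}

\begin{Prop}\label{exist}
There are $\delta,C>0$, depending only on $A$, with the following property. Suppose that $d\vp=0$ and that $\psi$ is a closed $4$-form with $\|{*\vp}-\psi\|\le\delta$. Then $N\times S^1$ has an $S^1$-invariant torsion free $Spin(7)$-structure $\Phi$ with
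\[\sup|\Phi-\Phi_0|+\|\Phi-\Phi_0\|\le C\|{*\vp}-\psi\|,\qquad \Phi_0:=d\tau\w\vp+*\vp.\]
\end{Prop}
\begin{proof}
All forms below are $S^1$-invariant. Apply (V2) to $f=|\mathcal L_{V_1}\cdots\mathcal L_{V_j}u|^2$ with $j\le9$. This gives
\begin{equation}\label{sob}
\sup|u|_9\le C\|u\|.
\end{equation}

We first solve the linear problem. Let $\xi$ be a smooth $4$-form with $\|\xi\|<\infty$. Let $\xi'$ be its $L^2$ projection to the closure of $d^*C_c^\infty$. Then $\xi-\xi'$ and $*\xi'$ are closed. So $T\xi:=*\xi'-\xi'$ is anti-self-dual and $u:=\xi+T\xi$ is closed. As $du=0$ and $u^+=\xi^+$, the form $u$ is smooth. Also $\|u\|_{L^2}\le2\|\xi\|_{L^2}$.

For $j\ge1$ the form $u_j=\mathcal L_{V_1}\cdots\mathcal L_{V_j}u$ has a compactly supported primitive, by Cartan's formula. Hence $\int u_j\w u_j=0$, that is
\[\int|u_j|^2=2\int|u_j^+|^2.\]
By (V1) the Lie derivatives of the projection to self-dual forms are bounded, so $|u_j^+|\le C(|\xi|_j+|u|_{j-1})$. We sum over the $V_i$, using the bounded overlap, and induct on $j$. This gives $\|T\xi\|\le C\|\xi\|$.

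The traceless symmetric endomorphisms act on $\Phi_0$ to give exactly the anti-self-dual $4$-forms \cite[\S10.5]{Joyce}. Exponentiating, each small anti-self-dual $\eta$ determines a $Spin(7)$-structure $\Phi_0+\eta+R(\eta)$. Here $R$ is a smooth equivariant pointwise function of $(\Phi_0,\eta)$ which vanishes to second order in $\eta$. In a derivative of $R(\eta)$ of order at most $16$, at most one factor carries more than $8$ derivatives. So for small $\eta,\eta'$ the estimate (\ref{sob}) gives
\[\|R(\eta)-R(\eta')\|\le C(\|\eta\|+\|\eta'\|)\|\eta-\eta'\|.\]
For small $\delta$ the iteration $\eta\mapsto T(*\vp-\psi+R(\eta))$, started at $0$, therefore converges. For its limit,
\[\Phi:=\Phi_0+\eta+R(\eta)=(d\tau\w\vp+\psi)+(*\vp-\psi+R(\eta)+\eta)\]
is closed. It is smooth because $d$ has injective symbol on anti-self-dual forms and $\eta$ is small.
\end{proof}

\section{A $K3$ surface with two involutions}\label{k3}

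Pairs of involutions of a $K3$ surface appear in the compact $G_2$ constructions of \cite{JK}. We need a pair whose fixed surfaces represent the K\"ahler classes.

\begin{Prop}\label{surface}
There is a hyperK\"ahler $K3$ surface $M$ with commuting isometric involutions $\iota_1,\iota_2$ such that:
\begin{enumerate}
\item $\iota_a$ preserves $\om_a$ and negates the other two K\"ahler forms;
\item $\iota_1\iota_2$ has no fixed points;
\item the fixed set $C_a$ of $\iota_a$ is a connected surface Poincar\'e dual to $[\om_a]$.
\end{enumerate}
\end{Prop}
\begin{proof}
No three of the six lines in $\mathbb P^2$ defined by
\[(\ell_1,\dots,\ell_6)=(z+y,\ z-y+x,\ z-y-x,\ 10y+x,\ 10y-x,\ 100y-z)\]
are concurrent. So the equations $w_j^2=\ell_j$ define a smooth intersection of three quadrics $M_0\subset\mathbb P^5$, which is a $K3$ surface. Let $\iota_1$ be complex conjugation, and let $\iota_2$ be its composite with $\mathrm{diag}(1,1,1,-1,-1,-1)$. A fixed point of $\iota_1\iota_2$ would lie over three of the lines, so (2) holds. Take $\om_3$ to be the Ricci-flat K\"ahler form in the hyperplane class. Then (1) holds for a suitable phase of $\om_1+i\om_2$.

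The fixed sets lie over the regions of $\R\mathbb P^2$ where the $\ell_j$ have signs $(++++++)$ and $(+++---)$. Both regions are pentagons. So each $C_a$ is connected and consists of $32$ pentagons, four meeting at each vertex. Thus $\chi(C_a)=-8$. As $C_a$ is a $J_a$-holomorphic curve, $C_a^2=8$. It remains to move the periods to $[\om_a]=C_a$.

Let $L_a\subset H^2(M_0,\Z)$ be the sublattice on which the involutions act as they do on $\om_a$. By the Lefschetz formula, $\iota_1,\iota_2$ and $\iota_1\iota_2$ have traces $-10,-10$ and $-2$ on $H^2$. So no non-zero class is fixed by both involutions, and $L_1,L_2,L_3$ have signatures $(1,5)$, $(1,5)$, $(1,9)$. The lattice $L_3$ is the invariant lattice $U(2)\oplus E_8(-2)$ of an Enriques involution \cite[Ch.~VIII]{BHPV}. Hence $L':=L_3^\perp$ has discriminant $2^{10}$, and every vector of its dual has integer square.

\textit{We claim that no root of $L'$, that is no class of square $-2$, is orthogonal to both $C_1$ and $C_2$.} The quotients $S_a=M_0/\iota_a$ are simply connected complex surfaces of signature $-4$, and $c_a=c_1(S_a)$ pulls back to $C_a$. Put $R=H^2(S_1,\Z)\oplus H^2(S_2,\Z)$. The pull-back $p:R\to L'$ doubles the intersection form, so its image has discriminant $2^{12}$ and index two. Thus $L'$ is generated by $p(R)$ and one vector $\frac12p(u)$. If $y\cdot u$ is even, then $\frac12p(y)$ lies in the dual of $L'$, so $y^2$ is even. Since $R$ is odd, it follows that $u$ is characteristic.

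Let $\delta\in L'$ be orthogonal to $C_1$ and $C_2$. If $\delta=p(y_1+y_2)$, then $y_a^2\equiv y_a\cdot c_a=0$ modulo $2$. Otherwise $\delta=\frac12p(y_1+y_2)$ with $y_a$ characteristic, and $y_a^2\equiv-4$ modulo $8$. In both cases $4$ divides $\delta^2$, which proves the claim.

Consider triples of classes $p_a\in L_a\otimes\R$ of square $8$ such that no root is orthogonal to all three. By the Torelli theorem and the surjectivity of the period map \cite[Ch.~VIII]{BHPV}, a path of such triples starting at the periods of $M_0$ lifts to a deformation of $M_0$ together with its involutions. Move $p_3$ slightly to a generic class, so that only roots in $L'$ matter.

A root of $L'$ lying in neither $L_1$ nor $L_2$ excludes a set of pairs $(p_1,p_2)$ of codimension two, and these sets are locally finite. A root $\delta\in L_a$ with $\delta\cdot\om_a>0$ is effective for $J_a$ on $M_0$. Since $C_a$ is nef we have $\delta\cdot C_a\ge0$, and the inequality is strict by the claim. So no wall separates $[\om_a]$ from $C_a$, and there is a path ending at $(C_1,C_2,p_3)$.
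\end{proof}

\section{A complete $G_2$ metric}\label{glue}

Fix $M$ as in Proposition \ref{surface}. Let $\Gamma=\langle\iota_1,\iota_2\rangle$ act on $B=M\times\R$, with both $\iota_a$ sending $t$ to $-t$. The action is free outside the disjoint surfaces $Z_a=C_a\times\{0\}$. We shall build a $\T^2$ bundle with fibres of size $\ep$ over the complement of $Z=Z_1\cup Z_2$, divide by $\Gamma$, and fill in Atiyah-Hitchin manifolds along $Z$. We describe the construction near $Z_1$. The substitution $(\om_1,\om_2,e^1,e^2)\mapsto(\om_2,-\om_1,e^2,-e^1)$ gives it near $Z_2$.

Identify a neighbourhood of $Z_1$ with a disc bundle in its normal bundle, with the normal connection and fibre coordinates $y=(t,y_2,y_3)$. Put $r=|y|$. A form is $O(r^\mu)$ if this bound holds for it and for all its iterated derivatives along vector fields tangent to $Z_1$. Exponential bounds are also understood to hold for all derivatives.

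\subsection{The linearised solution}
Put $\kappa=4\pi$. Let $\Delta$ be the Hodge Laplacian of $M$ and let $\delta_{C_a}$ be the current of integration on $C_a$. The harmonic part of $\delta_{C_a}$ is $\om_a$, so we may define
\[\al_a(t)=\kappa|t|\,\om_a-\kappa\,\Delta^{-1/2}e^{-|t|\sqrt\Delta}(\delta_{C_a}-\om_a),\qquad \al_a\w\om_a=v_a\vol .\]
Each $\al_a(t)$ is closed and of type $(1,1)$ for $J_a$, and
\begin{equation}\label{green}
(\partial_t^2-\Delta)\al_a=8\pi\,\delta(t)\,\delta_{C_a}.
\end{equation}
So $\al_a$ is smooth off $Z_a$, and $\al_a=\kappa|t|\om_a+O(e^{-c|t|})$ for large $|t|$. By elliptic regularity for conormal distributions \cite[\S18.2]{Hor}, the leading term of $\al_1$ at $Z_1$ is the Newtonian potential in each normal fibre:
\begin{equation}\label{sing}
\al_1=-\frac2r\,\om^\perp+O(r^{-1/2}).
\end{equation}
Here $\om^\perp=dy_2\w dy_3$ on the fibres, extended by the connection. In particular $\al_1\w\al_1=O(r^{-3/2})$.

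A closed $(1,1)$-form satisfies $\Delta\al_a=-d_MJ_ad_Mv_a$. So by (\ref{green}) the $2$-form
\[F_a=-\partial_t\al_a+dt\w J_ad_Mv_a\]
is closed on $B\setminus Z_a$. It is odd under $\iota_a$ and even under the other generator of $\Gamma$.

\subsection{The Atiyah-Hitchin manifold}
Let $S\to\R^3\setminus\{0\}$ be the circle bundle of unoriented lines tangent to the spheres $|x|=\text{const}$. The group $SO(3)$ acts on $S$. So does the antipodal map $j$, which reverses the fibres. Let $\theta^0$ be the Levi-Civita connection form, with period $2\pi$ and oriented so that $d\theta^0=-*dV$ for $V=1-2/|x|$. The Gibbons-Hawking forms $\theta^0\w dx_1+Vdx_2\w dx_3$ and their cyclic permutations have the primitives
\[\lambda^0_1=-x_1\theta^0+\Big(\frac12-\frac2{|x|}\Big)(x_2dx_3-x_3dx_2),\quad\text{etc.}\]

The Atiyah-Hitchin manifold $D$ is a complete hyperK\"ahler four-manifold on which $SO(3)$ acts with cohomogeneity one, rotating the K\"ahler forms. It has a single singular orbit $\R\mathbb P^2$. Its end is equivariantly identified with that of $S/j$, and there its K\"ahler forms are $d\lambda_i^0+O(e^{-c|x|})$, cf.~\cite{AH,GM,Fos}.

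Integrating the error from infinity gives primitives $\lambda_i^0+O(e^{-c|x|})$ on the end. These extend over $D$, because $D$ is rationally acyclic and its link is a rational homology sphere. We average them over $SO(3)$ and cut off the error. For large $K$ this yields an equivariant triple of $1$-forms $\lambda_i$ on $D$ such that $\lambda_i=\lambda^0_i$ for $|x|\ge K$, and such that the $d\lambda_i$ are within $O(e^{-cK})$ of the hyperK\"ahler triple.

\subsection{The torus bundle}
Off the $x_1$-axis, the directions of the circles of latitude form a section of $S$. It is invariant under $j$ and under the subgroup $O(2)\subset SO(3)$ preserving the axis. We define a circle bundle $P_1\to B\setminus Z_1$ as follows. Near $C_1\times\R$ it is given fibrewise by $S$. Elsewhere it is trivial, and the two pieces are glued by this section. We let $\iota_1$ act by $j$ on the first piece and by inversion on the second. We let $\iota_2$ act through $O(2)$ on the first piece and trivially on the fibres of the second. We extend $\theta^0$ near $Z_1$ by the normal connection. The bundle $P_2$ is defined in the same way.

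\begin{Lemma}\label{conn}
$P_1$ has a connection $\theta_1$ with curvature $F_1$ which is odd under $\iota_1$, even under $\iota_2$, and satisfies $\theta_1=\theta^0+O(r^{-1/2})$.
\end{Lemma}
\begin{proof}
By (\ref{sing}) we have $F_1-d\theta^0=O(r^{-3/2})$. So $F_1$ and the curvature of any connection on $P_1$ have the same integral over the normal spheres. The difference of their classes therefore comes from $H^2(B)$. On $M\times\{1\}$ it is a multiple of $[C_1]$, so it is even under $\iota_1$. It is also odd, so it vanishes. Hence a connection with curvature $F_1$ exists, and averaging gives the parities.

On each normal fibre, radial integration from $r=0$ gives a primitive of $F_1-d\theta^0$ that is $O(r^{-1/2})$. The punctured fibres are simply connected. So after changing $\theta_1$ by an exact form of the right parity, $\theta_1-\theta^0$ restricts to this primitive on each fibre. Its horizontal part then has radial derivative $O(r^{-3/2})$. Integrating inwards from a fixed radius shows that this part is $O(r^{-1/2})$ too.
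\end{proof}

Let $P=P_1\times_BP_2$ and $e^a=\ep\theta_a$. Near $Z_1$ the bundle $P_2$ is trivial with an angle $\vartheta$, and $\theta_2-d\vartheta$ is smooth.

We shall use a radial Poincar\'e lemma. Let $h_s$ be the dilations of the normal bundle, lifted to $P$ so as to preserve $\theta^0$ and $\vartheta$. Let $\sigma$ be a closed $\T^2$-invariant form near $Z_1$. Suppose that for each $l\ge1$ its coefficients with $l$ normal indices are $O(r^{m_l})$, where $m_l>-l$. Then
\[\mathcal I\sigma=\int_0^1h_s^*(r\partial_r\lrcorner\,\sigma)\frac{ds}s\]
converges, and its coefficients with $l-1$ normal indices are $O(r^{m_l+1})$. By Cartan's formula $\sigma-d\mathcal I\sigma=\lim_{s\to0}h_s^*\sigma$. This is a closed form with no normal indices. As $d\theta^0$ is non-zero on the normal fibres, it cannot involve $\theta^0$. Hence it is pulled back from $C_1\times S^1_\vartheta$.

\subsection{Closed forms on the torus bundle}
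Consider the closed $\Gamma$-invariant $4$-form
\[Q=F_1\w\al_2-F_2\w\al_1\]
on $B\setminus Z$. It decays exponentially in $|t|$, because $\om_1\w\om_2=0$. Near $Z_1$ it is $O(r^{-2})$, and all its terms have two or three normal indices. The form $\al_2$ is odd under $\iota_1$, so it pulls back to zero on $Z_1$. Hence the terms with two normal indices are $O(r^{-3/2})$. Thus $Q=d\mathcal IQ$ near $Z_1$, and likewise near $Z_2$.

Subtract from $Q$ the differentials of these primitives, suitably cut off. What remains is smooth on $B$ and decays exponentially. Since $H^3(M)=0$, integration in $t$ gives it an exponentially decaying primitive. After averaging we obtain a $\Gamma$-invariant $3$-form $\beta$ with $d\beta=-Q$. It is $O(e^{-c|t|})$ at infinity and $O(r^{-1})$ near $Z$. Its terms with one normal index are $O(r^{-1/2})$.

With $\tilde\om_a=\om_a+\ep\al_a$, we define $\Gamma$-invariant forms on $P$ by
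\begin{align*}
\vp'&=e^{12}\w dt+e^1\w\tilde\om_2-e^2\w\tilde\om_1-(1+\ep v_1+\ep v_2)\,dt\w\om_3+\ep^2\beta,\\
\psi'&=\Theta-e^{12}\w\om_3-dt\w\big(e^1\w(\tilde\om_1+\ep v_2\om_1)+e^2\w(\tilde\om_2+\ep v_1\om_2)\big),\\
\Theta&=(1+\ep v_1)(1+\ep v_2)\vol+\tfrac12\ep^2(\al_1^2+\al_2^2).
\end{align*}

\begin{Lemma}\label{closed}
The forms $\vp'$ and $\psi'$ are closed. Where $\ep\al_a$ and $\ep^2\beta$ are small, $\vp'$ is a $G_2$-structure. There $*\vp'-\psi'$ is a linear combination of the components of
\[\ep^2\al_1\w\al_1,\qquad \ep^2\al_2\w\al_2,\qquad\ep^2\al_1\otimes\al_2,\qquad\ep^2\beta,\]
with coefficients depending smoothly on $(\ep\al_1,\ep\al_2,\ep^2\beta)$.
\end{Lemma}
\begin{proof}
For a $1$-form $\xi$ on $M$ we have
\begin{align*}
J_1\xi\w\om_2&=-\xi\w\om_3,& J_2\xi\w\om_1&=\xi\w\om_3,\\
J_1\xi\w\om_3&=\xi\w\om_2,& J_2\xi\w\om_3&=-\xi\w\om_1.
\end{align*}
In $d\vp'$ the terms containing $e^a$ cancel because $d\al_a=-dt\w F_a$. The other terms of order $\ep$ cancel by the first line and the type of $\al_a$. What is left is $\ep^2(Q+d\beta)=0$. In $d\psi'$ the terms containing $e^a$ cancel by the second line. What is left is the product of $dt$ with
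\[\partial_t\Theta-\ep\,\partial_t\al_1\w(\tilde\om_1+\ep v_2\om_1)-\ep\,\partial_t\al_2\w(\tilde\om_2+\ep v_1\om_2)=0.\]

The last statement is pointwise algebra. If $\al_2=0$ and $\beta=0$, then
\begin{equation}\label{su3}
\vp'=-e^2\w\om+\operatorname{Re}\Om,\qquad\psi'=\tfrac12\om^2+e^2\w\operatorname{Im}\Om,
\end{equation}
where $\om=e^1\w dt+\tilde\om_1$, $\Om=(e^1+iWdt)\w(\om_2+i\om_3)$ and $W=1+\ep v_1$. The pair $(\om,\Om)$ is an $SU(3)$-structure, and so $\psi'=*\vp'$, when $W\vol=\frac12\tilde\om_1^2$. The two sides of this condition differ by $\frac12\ep^2\al_1^2$. The same holds with the indices exchanged, and Taylor's formula gives the claim.
\end{proof}

\subsection{The approximate solution}
Let $\mathcal D\to C_1$ be the bundle with fibre $D$ associated with the normal bundle of $Z_1$. The rule $y=\ep x$ identifies the end of $\mathcal D\times S^1_\vartheta$ with $P/\iota_1$ near $Z_1$. The involution $\iota_2$ extends to $\mathcal D\times S^1_\vartheta$, and it acts freely because it does so on $C_1$. Gluing in the quotient, and doing the same at $Z_2$, turns $P/\Gamma$ into a smooth manifold $N$. It has one end, namely $(Y\times(1,\infty))/\iota_1\iota_2$ with $Y=P|_{t=1}$.

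\textit{Near $Z_1$.} Along $C_1$ write $\om_2+i\om_3=\zeta\w(dy_2+idy_3)$, where $\zeta$ is a local $(1,0)$-form on $C_1$. Extend the $\lambda_i$ using the connection. Then $\lambda_1$ and $\zeta\w(\lambda_2+i\lambda_3)$ are globally defined on $\mathcal D$. Put
\[\om=\om_1|_{C_1}+\ep^2d\lambda_1,\qquad\Om=\ep^2d\big(\zeta\w(\lambda_2+i\lambda_3)\big).\]
Define closed forms $\vp^D,\psi^D$ by (\ref{su3}), with $\ep\,d\vartheta$ in place of $e^2$. The surface $C_1$ is totally geodesic, so $\zeta\w(dy_2+idy_3)$ is parallel along it. Hence the differentials above agree with the fibrewise ones, apart from curvature terms of norm $O(K^2\ep^2)$ on $\{|x|\le2K\}$. For a hyperK\"ahler triple the fibrewise forms give an $SU(3)$-structure. So on this region
\begin{equation}\label{core}
*\vp^D-\psi^D=O(e^{-cK})+O(K^2\ep^2).
\end{equation}

Using $\lambda^0$ in place of $\lambda$ gives closed forms $\vp^0,\psi^0$ defined for all small $r>0$. They equal $\vp^D,\psi^D$ for $r\ge K\ep$. Up to curvature terms they are the forms (\ref{su3}) with $\al_1=-2\om^\perp/r$ and with the triple of $M$ frozen along $C_1$. Expand $\vp'-\vp^0$ and $\psi'-\psi^0$ in $\ep\theta^0$, $\ep\,d\vartheta$ and forms on $B$. By (\ref{sing}), Lemma \ref{conn} and the bounds on $\beta$, the coefficients have the form
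\[\sigma_0+\ep\sigma_1+\ep^2\sigma_2,\qquad\sigma_m=O(r^{1/2-m}).\]
Moreover the terms of $\sigma_2$ with one normal index are $O(r^{-1/2})$. For $\vp'$ this holds because $\om^\perp$ has two normal indices. For $\psi'$ there are no such terms, since $\sigma_2$ is a $4$-form on $B$.

So the Poincar\'e lemma applies, and $\vp'=\vp^0+\gamma+d\xi$ with $\gamma$ a closed form on $C_1\times S^1_\vartheta$. On $\{K\ep\le r\le2K\ep\}$ we have $|\xi|\le C_K\ep^{3/2}$, and hence $|\gamma|\le C_K\ep^{1/2}$. Let $\chi$ be a function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. On $\{r\le2K\ep\}$ we replace $\vp'$ by
\[\vp=\vp^D+\gamma+d\big(\chi(r/K\ep)\,\xi\big).\]
We define $\psi$ there in the same way.

\textit{On the end.} Trivialise $P$ along the $t$-lines by parallel transport. Then $e^a=e^a_\infty+O(\ep e^{-ct})$ with $de^a_\infty=-\ep\kappa\om_a$. Let $\vp_\infty$ be the structure (\ref{phiinf}) for these connections and
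\[H_1=H_2=H:=1+\ep\kappa t .\]
Substituting $\al_a=\kappa t\om_a$ and $\beta=0$ into $\vp'$ and $\psi'$, we find
\begin{align*}
\vp_\infty-\vp'&=d(p_1\om_3)+O(\ep e^{-ct}),\\
*\vp_\infty-\psi'&=d\big(p_2(e^1_\infty\w\om_1+e^2_\infty\w\om_2)\big)+O(\ep e^{-ct}),
\end{align*}
where
\[p_1=-\int_0^t(H^4-4H+3)\,dt,\qquad p_2=-\int_0^t(H^3-3H+2)\,dt .\]
These polynomials are divisible by $\ep^2$. We add the two exact terms to $\vp'$ and $\psi'$, with $\chi(t)p_i$ in place of $p_i$. For $K$ large and then $\ep$ small, we have now defined a closed $G_2$-structure $\vp$ with complete metric and a closed $4$-form $\psi$ on $N$.

\subsection{The estimates}
We take $v=\ep^5$, and let $\mathcal V$ consist of the following fields.
\begin{enumerate}
\item Near $Z_1$, finitely many fixed fields spanning the tangent spaces of $(\mathcal D\times S^1_\vartheta)/\iota_2$. Each is either a horizontal lift from $C_1/\iota_2$ or tangent to the fibres $D\times S^1_\vartheta$. Outside a compact set each is invariant under dilations and under the local torus action. We cut them off at a fixed small value of $r$, and do the same at $Z_2$.
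\item Over a compact part of $(B\setminus Z)/\Gamma$, finitely many fixed fields that are invariant under the local torus action and span.
\item On the end, $\partial_t$ and a fixed spanning set of such fields on $Y/\iota_1\iota_2$, multiplied by the integer translates of a bump function of $t$.
\end{enumerate}

To check (V1), use a coframe adapted to these fields and independent of $\ep$. Near $Z_1$ it consists of forms on $C_1$, the forms $r^{-1}dy_i$, and $\theta^0,d\vartheta$. The metric of $\vp$ is uniformly equivalent to the diagonal metric in which these three groups of directions have lengths $1\ge r\ge\ep$. Over the compact part of $D$ the last two groups merge, with length $\ep$. On the end the groups are $\partial_t$, $TM$ and the torus, with lengths $H^2\ge H\ge\ep/H$.

The flow of each field in $\mathcal V$ preserves the corresponding tower of fibrations, except at the cut-off in (1), where the first two lengths are comparable. So the Lie derivative of a coframe element is a bounded combination of elements of comparable or greater length. After rescaling to unit length, the coframe therefore has bounded Lie derivatives of all orders. In this coframe the coefficients of $\vp$ have bounded derivatives along $\mathcal V$. This proves (V1). For the same reason all the pointwise bounds above hold for $|\cdot|_{16}$.

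Every point lies in a coordinate cube on which derivatives of order at most $7$ are bounded by $C|f|_7$, and on which the volume form is at least $c\ep^5$ times Lebesgue measure. Indeed two directions have length at least $c$, and the lengths of the other five have product at least $c\ep^5$. The embedding $W^{7,1}\subset L^\infty$ on the cube gives (V2). The constant $A$ is independent of $K$ and $\ep$, provided that $K$ is large and $\ep<\ep_0(K)$.

Finally we estimate $\mathcal E=*\vp-\psi$.
\begin{itemize}
\item The region $r\le2K\ep$ has volume $O(K^3\ep^5)$. By (\ref{core}) we have $|\mathcal E|_{16}\le Ce^{-cK}+C_K\ep^{1/2}$ there.
\item For $r\ge2K\ep$ near $Z$, Lemma \ref{closed} gives $|\mathcal E|_{16}\le C\ep^2r^{-3/2}$. The volume element is $O(\ep^2r^2dr)$, so this region contributes $O(\ep|\log\ep|)$ to $\|\mathcal E\|^2$.
\item Away from $Z$, Lemma \ref{closed} gives $|\mathcal E|_{16}\le C\ep^2(1+|t|)^C$ as long as $\ep t$ is small. For $t\ge2$, comparison with $\vp_\infty$ gives $|\mathcal E|_{16}\le C\ep e^{-ct}$. Together these yield $|\mathcal E|_{16}\le C\ep^{7/4}e^{-c'|t|}$. The volume element is $O(\ep^2H^4dt)$, so the contribution is $O(\ep^{1/2})$.
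\end{itemize}
Altogether
\begin{equation}\label{total}
\|\mathcal E\|^2\le CK^3e^{-2cK}+C_K\ep^{1/2}.
\end{equation}

\begin{Th}\label{main}
Let $M$ be the $K3$ surface of Proposition \ref{surface}, and let $Y\to M$ be the $\T^2$ bundle with curvature $(-4\pi\om_1,-4\pi\om_2)$. For every sufficiently small $\ep>0$ the manifold $N$ carries a torsion free $G_2$-structure $\tilde\vp$ whose metric is complete and has holonomy equal to $G_2$. The only end of $N$ is the quotient of $Y\times(1,\infty)$ by a lift of the Enriques involution $\iota_1\iota_2$. On it
\[|\tilde\vp-\vp_\infty|=o(t^{-2}),\qquad\tilde\vp-\vp_\infty\in L^2,\]
where $\vp_\infty$ is the Apostolov-Salamon structure (\ref{phiinf}) with $H_1=H_2=1+4\pi\ep t$. Large balls of radius $R$ have volume comparable to $R^{5/3}$.
\end{Th}
\begin{proof}
Choose $K$ large and then $\ep$ small in (\ref{total}). Proposition \ref{exist} gives an $S^1$-invariant torsion free $Spin(7)$-structure $\Phi$ on $N\times S^1$, uniformly close to $d\tau\w\vp+*\vp$. Its metric is therefore complete. On the end distance grows like $t^3$ and volume like $t^5$, which gives the volume growth. The coordinate cubes there have volume comparable to $\ep^2H^4$. So the Sobolev inequality on each cube shows that the correction is $o(t^{-2})$.

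The Killing field $\partial_\tau$ is bounded, and it satisfies $\nabla^*\nabla\partial_\tau=0$. Hence
\[\int_{B_R}|\nabla\partial_\tau|^2\le CR^{-2}\,\mathrm{Vol}(B_{2R})\to0.\]
So $\partial_\tau$ is parallel, and its length is its limit at infinity, namely $1$. It follows that $\tilde\vp=\partial_\tau\lrcorner\,\Phi$ is a torsion free $G_2$-structure on $N$ with the stated asymptotics.

The space $B\setminus Z$ is simply connected and the two Chern classes of $P$ are linearly independent. So $P/\Gamma$ has finite fundamental group. It is homotopy equivalent to the complement in $N$ of the singular orbits in the fibres $D$, and these have codimension two. Hence $\pi_1(N)$ is finite. If the holonomy were a proper subgroup of $G_2$, then by Berger's list and the de Rham theorem the universal cover would split as $\R\times N'$. The Ricci-flat factor $N'$ would have volume growth $R^{2/3}$. This is impossible, since such a manifold is either compact or has at least linear volume growth.
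\end{proof}

\noindent\textbf{Concluding Remarks.} Theorem \ref{nocap} does not apply to a finite quotient to which the spinor of (\ref{small}) fails to descend, and Theorem \ref{main} shows that such a quotient can have a cap when $q=2$. We have not been able to decide whether some finite quotient of the $Spin(7)$ metric, with $q=3$, has a smooth cap. Our construction would need a third involution. The product of the three would then act by $-1$ on $\R\times\T^3$ and preserve the hyperK\"ahler triple of the $K3$ surface, so it would have fixed points which the gluing above does not treat. It would also be interesting to know whether Corollary \ref{nil} holds without the assumption on diameter growth.

\end{document}
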